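\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}

\title{Kazhdan's property (T) for the handlebody group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mapping class group of a 3-dimensional handlebody of sufficiently large genus has Kazhdan's property (T). As an application, all of its finite index subgroups have finite abelianization. This answers a question of Hensel in large genus.
\end{abstract}

\maketitle

\section{Introduction}

Denote by $H_g$ the oriented 3-dimensional handlebody of genus $g$ and by $\Sigma_g$ its boundary. The {\it handlebody group} $\HH_g$ is the group of isotopy classes of orientation preserving diffeomorphisms of $H_g$. If diffeomorphisms and isotopies are required to fix a disk $D_0\subset\Sigma_g$ pointwise, we obtain a group $\HH_{g,1}$ which surjects onto $\HH_g$. We regard $\HH_{g,1}$ as a subgroup of the mapping class group of $\Sigma_{g,1}:=\Sigma_g-{\rm int}D_0$. A {\it meridian} is a simple closed curve which bounds a disk in $H_g$, and $t_c$ is the Dehn twist along a curve $c$.

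Let $G$ be a group with a finite generating set $X$. The {\it Kazhdan constant} $\kappa(G,X)$ is the infimum of $\max_{s\in X}\|sv-v\|$ over all unit vectors $v$ in unitary representations of $G$ without non-zero invariant vectors. The group has {\it property (T)} if $\kappa(G,X)>0$. This property passes to quotients and to finite index subgroups, and it forces the abelianization to be finite (see \cite{BHV}).

By a theorem of Griffiths~\cite{Griffiths}, $\HH_{g,1}$ surjects onto the automorphism group ${\rm Aut}F_g$ of the free group $F_g=\pi_1(H_g)$. This quotient has property (T) for $g\geq4$, by the computer assisted work of Kaluba-Nowak-Ozawa~\cite{KNO}, Kaluba-Kielak-Nowak~\cite{KKN} and Nitsche~\cite{Nitsche}. Fournier-Facio, Sauer and Schesler~\cite{FSS} recently deduced the case of large $g$ from an algebraic criterion. These results give no control over the kernel, which is generated by the twists along meridians.

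For $g=2,3$, the group $\HH_g$ has a finite index subgroup with infinite abelianization, because its quotient ${\rm Out}F_g$ has one. Hensel~\cite[Question~8.7]{Hensel} asked whether such a subgroup exists for $g\geq4$. The known results concern special subgroups. Omori~\cite{Omori} gave a normal generator for the handlebody subgroup of the Torelli group, and normal generators for the level $d$ subgroups of $\HH_{g,1}$. Using the first of these results, Holden proved the following theorem.

\begin{thm}[\cite{Holden}]
For $g\geq3$, a finite index subgroup of $\HH_g$ which contains the handlebody subgroup of the Torelli group has finite abelianization.
\end{thm}

For $g\geq 4$, she obtained the same conclusion for finite index subgroups which contain a large part of the group generated by meridian twists. Our main theorem removes all such hypotheses in large genus, and it applies to all unitary representations.

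\begin{thm}\label{mainthm}
There exist constants $g_0$ and $C$ such that $\HH_{g,1}$ and $\HH_g$ have property (T) for every $g\geq g_0$. More precisely, $\HH_{g,1}$ has a generating set $X$ with at most $Cg$ elements such that
\[
\frac{1}{C\sqrt g\,(\log g)^3}\leq\kappa(\HH_{g,1},X)\leq\frac{2}{\sqrt g}.
\]
\end{thm}

We prove Theorem~\ref{mainthm} in Section~\ref{section_proof}. The proof uses neither a computer nor property (T) for any other group. We do not compute $g_0$, and we make no claim for $4\leq g<g_0$.

The next corollary answers Hensel's question in the negative for all but finitely many $g$.

\begin{cor}\label{cor1}
For $g\geq g_0$, every finite index subgroup of $\HH_{g,1}$ or $\HH_g$ has finite abelianization. Moreover, every action of such a subgroup by automorphisms on a tree or on a finite dimensional ${\rm CAT}(0)$ cube complex has a fixed point.
\end{cor}

We also obtain a handlebody version of the conjecture of Putman and Wieland~\cite{PW} on the homology of finite covers. We take the base point of $\Sigma_g$ in $D_0$.

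\begin{cor}\label{cor2}
Let $g\geq g_0$ and let $K$ be a finite index characteristic subgroup of $\pi_1(\Sigma_g)$. Then every non-zero element of ${\rm H}^1(K;\mathbb Q)$ has an infinite orbit under $\HH_{g,1}$.
\end{cor}

The proofs of the corollaries are given in Section~\ref{section_cor}.

We outline the proof of Theorem~\ref{mainthm}. In Section~\ref{section_gen}, we arrange the handles along a binary tree whose edges are subdivided into about $L=(\log g)^3$ pieces, and we take generators which are local with respect to this tree. Suppose that their Laplacian has an eigenvector $x$ with a very small positive eigenvalue. After a normalization, a cutoff argument gives a cluster of $O(L)$ handles such that any vector nearly fixed by the cluster is at distance at least of order $L$ from $x$. On the other hand, the tree has exponential growth. Hence we can reach, by short words, a large set of handles which act almost trivially on the displacements of $x$ in the cluster. In Section~\ref{section_average}, we average handle slides over these handles. After a projection, this gives a vector nearly fixed by the cluster at distance $O(\sqrt L\log g)$, which is a contradiction.

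Several ingredients have earlier sources. The positivity of the products of commuting Laplacians is also used in \cite{KKN}. The cutoff argument is modeled on the criteria of Knabe~\cite{Knabe} and Gosset-Mozgunov~\cite{GM} for spin chains. Averaging over spare handles is a finite version of the weak limits in Olshanski's theory~\cite{Olshanski} for the infinite symmetric group. Proposition~\ref{distance} is a non-commutative analogue of an estimate of Kassabov~\cite{Kassabov} for ${\rm SL}(n,\mathbb Z)\ltimes\mathbb Z^n$.

\section{Generators for the handlebody group}\label{section_gen}

\subsection{Configurations and slides}

We use the following model of $\Sigma_{g,1}$. Take a circle in the interior of a planar disk, and $g$ small disks centered on the circle, numbered in cyclic order. Replace the $i$-th small disk by a copy $\Theta_i$ of a fixed one-holed torus, so that $\partial\Theta_i$ is a meridian. The torus $\Theta_i$ contains a meridian $a_i$ and a curve $b_i$ which meets $a_i$ once. Let $\omega_i$ be a half rotation of $\Theta_i$; it exchanges the two sides of $a_i$. For an interval $I\subset\{1,\dots,g\}$, let $\Theta_I$ be the part of $\Sigma_{g,1}$ over a small neighborhood of the convex hull of the disks in $I$.

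An {\it object} is either a {\it handle} $i\in\{1,\dots,g\}$ or a {\it block}, by which we mean an interval $I$ regarded as one indivisible piece. For an object $o$, we write $\partial o:=\partial\Theta_o$. A {\it configuration} $\OO$ is a set of disjoint objects. Let $\Sigma(\OO)$ be the part of $\Sigma_{g,1}$ over a small neighborhood of the convex hull of these objects, with ${\rm int}\,\Theta_I$ removed for each block $I\in\OO$. Its boundary components are meridians, so they cut off a handlebody. Denote by $\HH(\OO)$ the group of mapping classes of $\Sigma(\OO)$, fixing the boundary pointwise, which extend to this handlebody. We use the same symbol for an element of $\HH(\OO)$ and its image in $\HH_{g,1}$. Elements which come from configurations with disjoint convex hulls commute.

Suppose that $\OO$ lies in a given arc of the circle. We put a base point on the outer boundary of $\Sigma(\OO)$, facing the rest of the circle. A {\it tethered curve} in $\Sigma(\OO)$ is a simple closed curve together with an embedded arc, the {\it tether}, which joins it to the base point and is otherwise disjoint from it. A tethered curve for a subset of $\OO$ gives one for $\OO$, by extending the tether along a straight segment. Each $\partial o$ is tethered in the obvious way. The complement of $a_i\cup b_i$ in $\Theta_i$ is an annulus whose inner boundary has four sides. Three parallel arcs to three consecutive sides define tethered curves $a_i^+$, $b_i$ and $a_i^-$.

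If $\OO$ and $\OO'$ lie in disjoint arcs, then $\Sigma(\OO\cup\OO')$ is obtained by gluing $\Sigma(\OO)$ and $\Sigma(\OO')$ along an interval around the base points. For tethered curves $c$ in $\Sigma(\OO)$ and $c'$ in $\Sigma(\OO')$, let $c\#c'$ be their band sum along the tethers, and put
\[
\rho(c,c')=\rho(c',c):=t_{c\#c'}\,t_c^{-1}\,t_{c'}^{-1}.
\]
If $c$ or $c'$ is a meridian, this is an element of $\HH(\OO\cup\OO')$. For tethered curves $c$, $c'$ and $c''$ in three disjoint arcs, the lantern relation reads
\begin{equation}\label{lantern}
\rho(c\#c',c'')=\rho(c,c'')\rho(c',c'')\quad\text{or}\quad\rho(c\#c',c'')=\rho(c',c'')\rho(c,c'').
\end{equation}
Here $c\#c'$ is tethered on the side facing $c''$. Each of the two cyclic orders of the three arcs gives one of the two formulas.

The {\it feet} of $\OO$ are the sides $a_i^\pm$ for the handles $i\in\OO$ and the curves $\partial I$ for the blocks $I\in\OO$. For a foot $d$, we cut along $d$ if necessary and push the boundary component $d$ along loops. These {\it slides} of $d$, together with $t_d$, form a subgroup $\Pi_d(\OO)$ of $\HH(\OO)$. It is normalized by every element which fixes $d$. For example, $\rho(d,c)$ is a slide of $d$ along the loop defined by $c$. We often use the fact that slides of $d$ act transitively on the embedded arcs, in the cut surface, from a given point of another boundary component to $d$. To see this, shrink the arc by pushing $d$ along it.

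We also use the following cases of the change of coordinates principle, for two handles $j$ and $k$ in an arc.
\begin{enumerate}
\item[(C1)] There is an element of $\HH(\{j,k\})$, called a {\it switch}, which exchanges $\Theta_j$ and $\Theta_k$ and carries $\Theta_j$ with its tether to $\Theta_k$ with its tether by the standard identification.
\item[(C2)] For $\lambda\in\{a^+,a^-,b\}$, the tethered curves $\lambda_j$, $\lambda_k$ and $\lambda_j\#\lambda_k$ lie in one orbit of $\HH(\{j,k\})$.
\end{enumerate}
Indeed, a switch is a half twist corrected by twists along $\partial j$ and $\partial k$. In (C2), either all three curves are non-separating meridians, or each of them meets once a meridian which misses its tether. The handlebody group is transitive on oriented non-separating meridians, and slides of their feet adjust the remaining arcs.

\begin{lem}\label{slides}
Let $z\in\OO$ be a handle and let $d$ be a foot of another object of $\OO$. If a subgroup of $\HH(\OO)$ contains $\Pi_{a_z^+}(\OO)$, $\Pi_{a_z^-}(\OO)$, $t_d$ and $\rho(d,b_z)$, then it contains $\Pi_d(\OO)$.
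\end{lem}

\begin{proof}
Regard $d$ as a marked point of the cut surface. A simple loop at $d$ which crosses $a_z$ once consists of two disjoint arcs from $d$ to the feet of $z$. Slides of these feet act transitively on such pairs of arcs. By conjugating $\rho(d,b_z)$, we see that the subgroup contains the slides of $d$ along all such loops. These loops generate the fundamental group, because the loop $b_z$ multiplied by any other standard generator, with a suitable sign and on a suitable side, is again such a loop.
\end{proof}

The next lemma is essentially known (see \cite{Suzuki, Hensel}). We include a proof since we need it in the presence of blocks.

\begin{lem}\label{generation}
Let $\OO$ be a configuration with $n\geq1$ handles, and let $N$ be the subgroup of $\HH(\OO)$ generated by the groups $\Pi_d(\OO)$ for all feet $d$.
\begin{enumerate}
\item $\HH(\OO)$ is finitely generated. If $|\OO|\geq2$, it is generated by the groups $\HH(\{o,j\})$, where $j\in\OO$ is a handle and $o\in\OO-\{j\}$.
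\item $N$ is a normal subgroup of index at most two, and the quotient is generated by $\omega_i$ for any one handle $i\in\OO$.
\item If $n\geq3$, the abelianization of $\HH(\OO)$ is finite.
\end{enumerate}
\end{lem}

\begin{proof}
First suppose that there is no block, so that $\HH(\OO)=\HH_{n,1}$. Let $\Gamma$ be the stabilizer of the set $\{a_1,\dots,a_n\}$. The switches and the $\omega_i$ realize all signed permutations of these curves. The kernel $\Gamma_0$ of the map from $\Gamma$ to the signed permutation group comes from the pure mapping class group of a disk with $2n$ holes. It is generated by twists around one foot or two feet (see \cite{FM}), and it lies in $N$.

Any two complete meridian systems are related by handle slides and isotopies which avoid the outer boundary, since an isotopy across that boundary can be replaced by slides over all the other feet (see \cite[Sections~2 and~7]{OS}). Each handle slide of the standard system is realized by a $\Gamma$-conjugate of some $\rho(a_i^+,b_j)^{\pm1}$. Hence $\HH(\OO)$ is generated by $\Gamma$ and these elements. This proves (1). Since $\Gamma$ permutes the groups $\Pi_d(\OO)$, it also shows that $N$ is normal.

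For $m=a_i^+\#a_j^+$, each step of
\[
(a_i,a_j)\to(a_i,m)\to(a_j,m)\to(a_j,a_i)
\]
is a handle slide. Thus $N\cap\Gamma$ realizes every transposition up to signs. It follows that all the $\omega_i$ have the same image in $\HH(\OO)/N$, and that this image generates the quotient. Since $\omega_i^2\in\Gamma_0$, we get (2).

In general, by the Birman exact sequence, the kernel of the map which caps off the blocks is generated by the groups $\Pi_{\partial I}(\OO)$. This gives (2) and finite generation. For a handle $z$, the group $\Pi_{a_z^\pm}(\OO)$ is generated by
\begin{equation}\label{footgen}
t_{a_z},\quad t_{\partial z},\quad\rho(a_z^\pm,a_i^+),\quad\rho(a_z^\pm,b_i),\quad\rho(a_z^\pm,\partial I),
\end{equation}
where $i\ne z$ ranges over the handles and $I$ over the blocks. Hence (1) follows from Lemma~\ref{slides}.

For (3), let $K$ be the commutator subgroup. Let $c$ be $\partial o$ or a foot of an object $o$, and let $y,z$ be two handles different from $o$. By (C2), the three terms of \eqref{lantern} for $\rho(c,\lambda_y\#\lambda_z)$ are conjugate. Hence $\rho(c,\lambda_y)\in K$ for $\lambda\in\{a^+,a^-,b\}$. All twists along non-separating meridians are conjugate, so $\rho(a_i^+,a_y^+)\in K$ shows that they lie in $K$. Then $\rho(\partial o,a_y^+)\in K$ shows $t_{\partial o}\in K$. By \eqref{footgen} and Lemma~\ref{slides}, we have $N\subset K$.
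\end{proof}

We fix a finite symmetric generating set of $\HH_{2,1}$, and we denote its copy in $\HH(\{j,k\})$ by $X(j,k)$. We enlarge it so that $X(j,k)=X(k,j)$ and so that it contains $\omega_j$, $\omega_k$ and switches for both sides of the chord from $j$ to $k$. For a block $I$ and a handle $j\notin I$, we put
\[
X(I,j):=\{t_{a_j},\ t_{\partial j},\ \omega_j,\ t_{\partial I},\ \rho(\partial I,a_j^+),\ \rho(\partial I,b_j)\}^{\pm1}.
\]
This set generates $\HH(\{I,j\})$. We call the elements of the sets $X(o,j)$ {\it pair generators}. By (C1), for distinct handles $j,k$ outside an object $o$ we have
\begin{equation}\label{switch}
X(o,k)=\sigma X(o,j)\sigma^{-1}\quad\text{for some }\sigma\in X(j,k).
\end{equation}

\subsection{A generating set along a tree}\label{section_tree}

Let $g$ be large. Put $L:=\lceil\log g\rceil^3$, and define $h$ by $(2^h-1)L\leq g<(2^{h+1}-1)L$. Take the rooted binary tree with levels $0,\dots,h-1$. Replace each node by a descending path, called a {\it segment}, with at least $L$ and at most $3L$ vertices, so that the resulting rooted tree $\mathcal T$ has $g$ vertices. We number the vertices in depth-first preorder and identify them with the handles. Then the edges of $\mathcal T$ are non-crossing chords of the circle. The set $I_v$ which consists of a vertex $v$ and its descendants is an interval.

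We call $v$ {\it low} if its segment has level at least $h/2$. {\it From now on, all blocks are of the form $I_v$ with $v$ low.} For an edge $e$ from a parent $p$ to a child $v$, we define
\[
X_e:=\begin{cases}X(p,v)\cup X(I_v,p)&\text{if $v$ is low},\\ X(p,v)&\text{otherwise},\end{cases}
\qquad X:=\bigcup_eX_e.
\]
The cardinality of $X_e$ is bounded independently of $g$.

\begin{lem}\label{local}
\begin{enumerate}
\item If edges $e$ and $e'$ have no common vertex, then $X_e$ commutes with $X_{e'}$ elementwise.
\item Let $e_1,\dots,e_m$ be the path in $\mathcal T$ from a handle $j$ to the top vertex of an object $o$ which does not contain $j$. Every element of $X(o,j)$ has the form $s_1\cdots s_{m-1}s_ms_{m-1}^{-1}\cdots s_1^{-1}$ with $s_r\in X_{e_r}$.
\end{enumerate}
In particular, $X$ generates $\HH_{g,1}$.
\end{lem}

\begin{proof}
Let $e=\{p,v\}$ and $e'=\{p',v'\}$, where $v$ and $v'$ are the children. If $e'$ lies below $e$, then $\{p'\}\cup I_{v'}\subset I_v-\{v\}$. So the support of $X_{e'}$ lies in $\Theta_{I_v}$ and misses the chord $e$. If neither edge lies below the other, then $\{p\}\cup I_v$ and $\{p'\}\cup I_{v'}$ span disjoint subtrees of a non-crossing tree, so their convex hulls are disjoint. This proves (1). Repeated use of \eqref{switch} gives (2). The last assertion follows from Lemma~\ref{generation}~(1).
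\end{proof}

We define the Laplacians
\[
\Delta_e:=\sum_{s\in X_e}(1-s)^*(1-s),\qquad\Delta:=\sum_e\Delta_e.
\]
We will deduce Theorem~\ref{mainthm} from the following theorem.

\begin{thm}\label{gap}
For all sufficiently large $g$, the spectrum of $\Delta$ in any unitary representation of $\HH_{g,1}$ is disjoint from $(0,L^{-2}]$.
\end{thm}

\section{Averages of handle slides}\label{section_average}

\subsection{Clean functions}\label{section_clean}

In this section, $g$ ranges over an infinite set of integers with a non-principal ultrafilter. All data depend on $g$, and an assertion is required to hold for a set of $g$ in the ultrafilter. We are given orthogonal representations $V$ of $\HH_{g,1}$ on real Hilbert spaces, and vectors $x\in V$ such that
\begin{equation}\label{bounded}
\|sx-x\|\leq1\quad\text{for all }s\in X.
\end{equation}
We make no assumption on $\|x\|$.

A number is {\it moderate} if its absolute value is at most $L^m$ for some constant $m$. It is {\it negligible} if its absolute value is at most $L^{-m}$ for every constant $m$. For example, $2^{-\varepsilon h}$ is negligible for constant $\varepsilon>0$, and the square root of a non-negative negligible number is negligible. We write $\approx$ and $\lesssim$ for equality and inequality up to a negligible additive error. An estimate which holds for every sequence of choices holds for the worst one, and so it is uniform. Hence we may average such estimates, or add moderately many of them.

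A vector is moderate or negligible if its norm is. For a continuous affine function $f:V\to\mathbb R$, we use the norm $|f(x)|+\|\nabla f\|$. {\it All functions, and all vectors other than $x$, are assumed to be moderate in this section.} We use the right actions $f\gamma:=f\circ\gamma$ and $v\gamma:=\gamma^{-1}v$, so that $\nabla(f\gamma)=(\nabla f)\gamma$. We extend them linearly to the group ring, in which we regard probability measures as convex combinations. By \eqref{bounded}, words of moderate length in $X$, and probability measures on such words, preserve moderateness and the relation $\approx$. Pair generators have moderate length by Lemma~\ref{local}. We say that $\gamma$ {\it fixes} $f$ if $f\gamma\approx f$, and similarly for vectors.

A configuration $\OO$ is {\it bounded} if $|\OO|$ is bounded independently of $g$. Then its pattern of handles and blocks is constant along the ultrafilter, and we identify $\Sigma(\OO)$ with a surface which does not depend on $g$. {\it For bounded $\OO$, curves in $\Sigma(\OO)$ and elements of $\HH(\OO)$ are always taken independent of $g$ under this identification.} If $\OO$ has at least two objects and contains a handle, such an element is a product of boundedly many pair generators of $\OO$.

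\begin{defn}
A {\it window} is a block $U$ such that $1/|U|$ is negligible. A {\it reservoir} $Z$ is a set of at least six disjoint windows in an arc of the circle. Its windows other than the first and the last are {\it inner}. The {\it objects of $Z$} are its windows and the handles contained in them. A function or a vector is {\it clean} (for $Z$) if it is fixed by $X(o,j)$ whenever $o$ and $j$ are disjoint objects of $Z$ and $j$ is a handle.
\end{defn}

\begin{lem}\label{gradient}
If $\nabla f$ is clean, then $f$ is clean.
\end{lem}

\begin{proof}
Let $\OO$ be a bounded configuration of objects of $Z$ with at least three handles. For $\gamma\in\HH(\OO)$, we have $f\gamma\approx f+\chi(\gamma)$ for a number $\chi(\gamma)$. Then $\chi$ is a homomorphism from $\HH(\OO)$ to the torsion-free abelian group of moderate numbers modulo negligible ones. It vanishes by Lemma~\ref{generation}~(3).
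\end{proof}

Thus a clean vector $v$ is the gradient of the clean function $\langle\,\cdot-x,v\rangle$, and statements on clean functions also apply to clean vectors.

Until Section~\ref{section_measure}, we fix a reservoir $Z$ and a bounded configuration $S$ which lie in disjoint arcs. Note that $\HH(S)$ preserves cleanness. Let $c$ be a tethered curve in $\Sigma(S)$ and let $\lambda\in\{a^+,b\}$. If $\lambda=b$, we assume that $c$ is a meridian. For a handle $y$ and a window $U$ of $Z$, we put
\[
p_y:=\rho(c,\lambda_y),\qquad\mu(c,\lambda,U):=\frac1{|U|}\sum_{y\in U}p_y.
\]

\begin{lem}\label{average}
Write $\mu_U=\mu(c,\lambda,U)$. Let $v$ be a clean vector and let $f$ be a clean function.
\begin{enumerate}
\item $v\mu_U\approx v\mu_{U'}$ for any windows $U$ and $U'$ of $Z$.
\item $f\mu_U$ is clean, and it is fixed by $p_y$ for every handle $y$ of $Z$.
\item If a vector $w$ is fixed by all $p_y$, then $\langle v\mu_U,w\rangle\approx\langle v,w\rangle$. In particular, $\|v\|^2\approx\|v\mu_U\|^2+\|v-v\mu_U\|^2$.
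\end{enumerate}
\end{lem}

\begin{proof}
For handles $y<y'$ and $z<z'$ of $Z$, a bounded product of switches conjugates $(p_y,p_{y'})$ to $(p_z,p_{z'})$. Since $v$ is clean, there is a number $\alpha$ such that $\langle vp_y,vp_{y'}\rangle\approx\alpha$ for all $y\neq y'$. The diagonal terms have negligible total weight. Hence $\langle v\mu_U,v\mu_{U'}\rangle\approx\alpha$ for all $U$ and $U'$, equal or not. This gives (1).

Put $v=\nabla f$ and $\bar v=v\mu_U$. Consider a pair $\{o,j\}$ of objects of $Z$. If it avoids the first or the last window $U'$, then $X(o,j)$ commutes with $\mu_{U'}$, so it fixes $\bar v$ by (1). Otherwise, take a handle $k$ in an inner window. By \eqref{switch}, $X(o,j)$ is obtained from $X(o,k)$ and $X(k,j)$, to which the previous case applies. So $\bar v$ is clean, and $f\mu_U$ is clean by Lemma~\ref{gradient}.

To show that the $p_y$ fix $\bar v$, we may assume by (1) that $U$ is inner. By \eqref{lantern} and (C2), there is a handle $z$ in the first or the last window such that for all $y\in U$
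\begin{equation}\label{absorb}
p_yp_z=\rho(c,\lambda_y\#\lambda_z)=\gamma_yp_y\gamma_y^{-1}\quad\text{with }\gamma_y\in\HH(\{y,z\}).
\end{equation}
Since $v$ and $\bar v$ are clean, $\langle vp_yp_z,\bar v\rangle\approx\langle vp_y,\bar v\rangle$. Averaging over $y$ gives $\langle\bar vp_z,\bar v\rangle\approx\|\bar v\|^2$, that is, $\bar vp_z\approx\bar v$. All the $p_y$ are conjugate by switches. Hence $f\mu_Up_y\approx f\mu_U+\chi$ for a number $\chi$ which does not depend on $y$. Relation~\eqref{absorb} gives $2\chi\approx\chi$. This proves (2).

For (3), average $\langle vp_y,w\rangle\approx\langle v,w\rangle$ over $y$, and then take $w=v\mu_U$.
\end{proof}

Part (1) of this lemma concerns only gradients. The purpose of the next two subsections is to control the constant terms as well.

\subsection{Slides of the handles of the reservoir}

Let $u$ be the interval of $\partial\Sigma(S)$ around the base point. A {\it line} is a properly embedded arc $\ell$ in $\Sigma(S)$ with both ends in $u$. Closing $\ell$ along $u$ and pushing it into the interior gives a tethered curve $c_\ell$. For an inner window $U$, we put $B_\ell^U:=\mu(c_\ell,a^+,U)$. This measure slides a foot of a random handle of $U$ along $\ell$.

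\begin{lem}\label{commute}
Let $f$ be clean, and let $U$ and $U'$ be distinct inner windows. For disjoint lines $\ell$ and $\ell'$, we have
\[
fB_\ell^UB_{\ell'}^{U'}\approx fB_{\ell'}^{U'}B_\ell^U.
\]
Moreover, $fB_\ell^U\approx fB_\ell^{U'}$.
\end{lem}

\begin{proof}
By \eqref{lantern}, we can choose a handle $z$ in the first or the last window such that $\tilde c:=c_\ell\#b_z$ satisfies
\[
\rho(\tilde c,a_y^+)=\rho(b_z,a_y^+)\rho(c_\ell,a_y^+)\quad\text{for all }y\in U.
\]
The first factor lies in $\HH(\{y,z\})$. Hence the average $\tilde B$ of the left hand side acts on every clean function as $B_\ell^U$ does, up to $\approx$. In the same way, we choose $z'\neq z$, $\tilde c'$ and $\tilde B'$ for $\ell'$ and $U'$.

Put $\OO=\{z,z',U,U'\}$, so that $\Sigma(S\cup\OO)=\Sigma(S)\cup_u\Sigma(\OO)$. After widening the band, $\tilde c$ is the union of $\ell$ and an arc in $\Sigma(\OO)$ which crosses $a_z$ once and misses $a_{z'}$. Let $\tau\subset\Sigma(\OO)$ be the tether from this arc to $\partial U$. Then $\tilde B$ is supported in a neighborhood of $\tilde c\cup\tau\cup\Theta_U$.

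Cut $\Sigma(\OO)$ along $a_z$ and $a_{z'}$. We obtain a disk with six holes, in which $\tilde c\cup\tau$ becomes a union $F$ of two disjoint trees. Each tree meets the outer boundary in one endpoint of $\ell$, and $F$ meets each of the holes $a_z^+$, $a_z^-$ and $\partial U$ in one point. Similarly, we have $F'$ for the other three holes. The complement of a neighborhood of $F$ and its three holes is a disk with three holes, whose outer boundary contains the endpoints of $\ell'$. Hence there is a diffeomorphism $k$ of the cut surface, equal to the identity on the boundary, such that $k(F')\cap F=\emptyset$. It defines an element $k\in\HH(\OO)$, because it is supported away from a complete meridian system.

Since $\ell\cap\ell'=\emptyset$, the measures $\tilde B$ and $k\tilde B'k^{-1}$ are supported on disjoint subsurfaces, so they commute. Clean functions are fixed by $k$, and $B_{\ell'}^{U'}$ preserves cleanness. Thus $k\tilde B'k^{-1}$ acts on clean functions as $B_{\ell'}^{U'}$ does. This proves the first assertion.

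If $\ell'$ is parallel to $\ell$, then $c_{\ell'}=c_\ell$. By Lemma~\ref{average}~(2), the two sides of the first assertion are then $\approx fB_\ell^U$ and $\approx fB_\ell^{U'}$, respectively.
\end{proof}

We may therefore write $B_\ell$ for the action of $B_\ell^U$ on clean functions. A {\it line system} $\mathcal L$ is a finite set of disjoint lines whose classes generate $\pi_1(\Sigma(S),u)$. Trivial and parallel lines are allowed. We put $B_{\mathcal L}:=\prod_{\ell\in\mathcal L}B_\ell$, where the order is irrelevant by Lemma~\ref{commute}. The tethered curves $a_i^+$, $b_i$ and $\partial I$, for the handles $i$ and the blocks $I$ of $S$, come from a line system. We call it the {\it standard} one.

A clean function is {\it transparent} if it is fixed by $\rho(c,a_y^+)$ for every tethered curve $c$ in $\Sigma(S)$ and every handle $y$ of $Z$. The group $\HH(S)$ preserves transparency.

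\begin{prop}\label{stageB}
For a clean function $f$, the function $fB_{\mathcal L}$ is transparent and, up to $\approx$, independent of $\mathcal L$. In particular, $fsB_{\mathcal L}\approx fB_{\mathcal L}s$ for all $s\in\HH(S)$.
\end{prop}

\begin{proof}
By Lemmas~\ref{average} and~\ref{commute}, $fB_{\mathcal L}$ is fixed by $t_{a_y}$ and by the slides of $a_y^+$ along the lines of $\mathcal L$. Since these lines generate the fundamental group, $fB_{\mathcal L}$ is transparent. Consequently, adding further disjoint lines to $\mathcal L$ does not change $fB_{\mathcal L}$.

We compare two transverse line systems $\mathcal L$ and $\mathcal L'$ by surgery, as in \cite{Hatcher}. If they are disjoint, both are contained in the system $\mathcal L\cup\mathcal L'$. Otherwise, take a line of $\mathcal L'$ which meets $\mathcal L$, and follow it from an endpoint to its first intersection with a line $\ell\in\mathcal L$. Surgery along this initial arc divides $\ell$ into two lines $\ell_1$ and $\ell_2$, whose product is homotopic to $\ell$. They can be made disjoint from $\mathcal L$ and from each other. Then $(\mathcal L-\{\ell\})\cup\{\ell_1,\ell_2\}$ is a line system which has fewer intersections with $\mathcal L'$. It gives the same function as $\mathcal L$, since both are contained in $\mathcal L\cup\{\ell_1,\ell_2\}$. The independence follows by induction; the number of steps does not depend on $g$.

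The last assertion follows from $sB_{\mathcal L}s^{-1}=B_{s(\mathcal L)}$.
\end{proof}

\subsection{Slides over the handles of the reservoir}

For a foot $d$ of $S$ and an inner window $U$, we put $A_d:=\mu(d,b,U)$. This measure slides $d$ over a random handle of $U$.

\begin{prop}\label{stageA}
Let $f$ be transparent. Then $fA_d$ is transparent, and
\[
fsA_d\approx fA_d\approx fA_ds\quad\text{for all }s\in\Pi_d(S).
\]
\end{prop}

\begin{proof}
Let $\OO$ be a bounded configuration of objects of $Z$. We first claim that a transparent function is fixed by $\Pi_{d'}(S\cup\OO)$ for every foot $d'$ of $\OO$. For $d'=a_z^+$, this follows from \eqref{footgen}. For $d'=a_z^-$, we conjugate by $\omega_z$. For the boundary of a window, we apply Lemma~\ref{slides}, after adding a handle to $\OO$ if necessary.

Write $p_y=\rho(d,b_y)$ and take a handle $z\notin U$ of $Z$. For $y\in U$, the element $p_y$ fixes $a_z$, so it normalizes $\Pi_{a_z^+}(S\cup\{y,z\})$. By the claim, this group fixes $fp_y$. Averaging over $y$, we see that every $\rho(c,a_z^+)$ fixes $fA_d$. Since $fA_d$ is clean, the same holds for all handles of $Z$ in place of $z$. So $fA_d$ is transparent.

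By Lemma~\ref{average}, $fA_d$ is fixed by $p_z$ and $t_{a_z}$, and hence by $t_m$ for $m:=p_z(a_z)$. The curve $m$ is a band sum of $a_z$ and $d$. Thus $t_mt_{a_z}^{-1}t_d^{-1}$ is a slide of a foot of $z$, and it fixes $fA_d$ by the claim. Therefore $t_d$ fixes $fA_d$. By Lemma~\ref{slides}, the whole group $\Pi_d(S\cup\{z\})$ fixes $fA_d$. This gives $fA_ds\approx fA_d$.

Let $\tau$ be the tether from $d$ to $\partial U$ in $\Sigma(S\cup\{U\})$. The arc $s(\tau)$ has the same endpoints. There is a slide $k$ of $\partial U$, supported away from $d$, with $k(\tau)=s(\tau)$. Then $k^{-1}s$ is the identity on $d\cup\tau\cup\Theta_U$, so it commutes with $A_d$. By the claim, $k$ fixes both $f$ and $fA_d$. Hence
\[
fsA_d\approx fk^{-1}sA_d=fA_dk^{-1}s\approx fA_ds\approx fA_d.\qedhere
\]
\end{proof}

\subsection{An almost invariant measure}\label{section_measure}

We now allow $S$ to be unbounded. We assume that $|S|$ is moderate, and that $S$ has at least two handles and boundedly many blocks. Let $Z$ be a reservoir with $6|S|$ windows in an arc disjoint from that of $S$. We divide $Z$ into sets $Z_o$ of six consecutive windows, for $o\in S$, so that the convex hulls of the configurations $\{o\}\cup Z_o$ are disjoint.

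For a handle $i$ and a block $I$ of $S$, we put $\Omega_i:=(1+\omega_i)/2$ and
\begin{align*}
\nu_i&:=\Omega_i\ \mu(a_i^+,a^+,U_1)\ \mu(b_i,a^+,U_2)\ \mu(a_i^+,b,U_3)\ \mu(a_i^-,b,U_4)\ \Omega_i,\\
\nu_I&:=\mu(\partial I,a^+,U_1)\ \mu(\partial I,b,U_3).
\end{align*}
Here $U_1,\dots,U_4$ are the inner windows of $Z_i$ or $Z_I$. We label them so that the tethers from $a_i^+$ to $U_3$ and from $a_i^-$ to $U_4$ are disjoint. Factors which belong to different objects commute. We define the probability measure
\[
\nu=\nu(S,Z):=\prod_{o\in S}\nu_o.
\]

\begin{prop}\label{invariant}
Let $f$ be clean for $Z$, and let $s$ be a product of moderately many pair generators of $S$. Then $fs\nu\approx f\nu\approx f\nu s$.
\end{prop}

\begin{proof}
First suppose that $S$ is bounded and $s\in\HH(S)$. Collecting the factors, we have $\nu=\Omega BA\Omega$. Here $\Omega=\prod_i\Omega_i$, the measure $B$ is $B_{\mathcal L}$ for the standard line system, and $A$ is the product of the commuting measures $A_d$ over the feet of $S$. Let $N\subset\HH(S)$ be as in Lemma~\ref{generation}.

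We can move any $A_d$ to either end of $A$. So Proposition~\ref{stageA} gives $f'nA\approx f'A\approx f'An$ for every transparent $f'$ and $n\in N$. By Proposition~\ref{stageB}, we have $f\gamma BA\approx fB\gamma A$ for $\gamma\in\HH(S)$. Hence, up to $\approx$, the function $f\gamma BA\gamma'$ depends only on the classes of $\gamma$ and $\gamma'$ in $\HH(S)/N$. By Lemma~\ref{generation}~(2), the image of $\Omega$ in this quotient is the uniform measure. The assertion follows in this case.

In general, let $S_0$ be a bounded set of consecutive objects of $S$ with at least two handles, and let $Z_0$ be the union of the $Z_o$ for $o\in S_0$. Write $\nu=\nu'\,\nu(S_0,Z_0)$. The measure $\nu'$ is supported away from the convex hull of $S_0\cup Z_0$. So it commutes with $\HH(S_0)$, and $f\nu'$ is clean for $Z_0$. By the first case, the assertion holds for the pair generators of $S_0$.

Since $S$ has boundedly many blocks, \eqref{switch} shows that every pair generator of $S$ is a product of $O(|S|)$ pair generators of such sets $S_0$. These elements commute with the pair generators of $Z$. We remove the letters of $s$ one at a time and add the moderately many errors.
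\end{proof}

The measure $\nu$ has about $|S|$ factors, and each of them may move a vector by as much as one slide to the reservoir does. The next proposition shows that this cost is paid only boundedly many times. Let $i_1,\dots,i_k$ be the handles of $S$, in their order along the arc.

\begin{prop}\label{distance}
Let $\xi$ be a vector which is clean for $Z$, and put
\[
\delta_j:=\max\{\|\xi s-\xi\|\mid s\in X(i_{j-1},i_j)\}\qquad(2\leq j\leq k).
\]
Suppose that $\sum_j\delta_j\leq R$, and that $\|\xi s-\xi\|\leq R$ for all $s\in X(o,y)$, where $o\in S$ and $y$ is a handle of $Z$. Then $\|\xi-\xi\nu\|\lesssim CR$ for a constant $C$.
\end{prop}

\begin{proof}
For probability measures $\mu$ and $\mu'$, we have $\|\xi-\xi\mu\mu'\|\leq\|\xi-\xi\mu\|+\|\xi-\xi\mu'\|$. We collect the factors of $\nu$ according to their position in $\nu_i$ or $\nu_I$. The factors $\Omega_i$ contribute at most $CR$ in total, and so do the boundedly many factors for the blocks. It remains to consider
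\[
\mu_j:=\mu(c_{i_j},\lambda,\,\cdot\,)\qquad(1\leq j\leq k),
\]
where $(c,\lambda)$ is one of $(a^+,a^+)$, $(b,a^+)$, $(a^+,b)$ and $(a^-,b)$. Put
\[
\xi_j:=\xi\mu_1\cdots\mu_{j-1}(1-\mu_j).
\]
Then $\xi-\xi\mu_1\cdots\mu_k=\sum_j\xi_j$ and $\|\xi_1\|\leq CR$. So it is enough to prove
\begin{equation}\label{decay}
\|\xi_j\|\lesssim2^{-1/2}\|\xi_{j-1}\|+C\delta_j\qquad(2\leq j\leq k)
\end{equation}
and to sum over $j$.

Fix $j$ and put $\zeta:=\xi\mu_1\cdots\mu_{j-2}$. This vector is clean for $Z_{i_{j-1}}\cup Z_{i_j}$, and it is moved by at most $\delta_j$ under $X(i_{j-1},i_j)$. Consider the three tethered curves
\[
c^1:=c_{i_{j-1}},\qquad c^2:=c_{i_j},\qquad c^3:=c^1\#c^2.
\]
Put $p_y^m:=\rho(c^m,\lambda_y)$. Let $Q_1:=\mu_{j-1}$ and $Q_2:=\mu_j$, and let $Q_3$ be the average of $p_y^3$ over a window of $Z_{i_j}$. Put $r_m:=\|\zeta-\zeta Q_m\|$, so that $r_1=\|\xi_{j-1}\|$.

By (C2), there is an element $s$ of bounded length in $X(i_{j-1},i_j)$ with $s(c^1)=c^m$. By Lemma~\ref{average}~(1), we have $\zeta Q_m\approx\zeta sQ_1s^{-1}$. Hence
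\begin{equation}\label{equal}
r_m\approx\|\zeta s-\zeta sQ_1\|\leq r_1+C\delta_j\qquad(m=2,3).
\end{equation}

The vector $\zeta Q_1Q_2=\zeta Q_2Q_1$ is fixed by $p_y^1$ and $p_y^2$. By \eqref{lantern}, it is also fixed by $p_y^3$. Thus $\eta:=\zeta-\zeta Q_1Q_2$ satisfies
\[
\eta Q_1Q_2\approx0,\qquad\eta Q_1\approx\xi_j,\qquad\|\eta Q_m\|^2\approx\|\eta\|^2-r_m^2.
\]

We claim that the three vectors $v_m:=\eta Q_m$ have negligible pairwise inner products. By Lemma~\ref{average}~(3), $\langle v_1,v_2\rangle\approx\langle v_1Q_2,v_2\rangle\approx0$. If $p_y^3=p_y^1p_y^2$, then
\[
\langle v_1,v_3\rangle\approx\langle v_1p_y^3,v_3\rangle\approx\langle v_1p_y^2,v_3\rangle,
\]
and the average over $y$ is $\langle v_1Q_2,v_3\rangle\approx0$. If $p_y^3=p_y^2p_y^1$, we use $(p_y^3)^{-1}$ instead and obtain
\[
\langle v_1,v_3\rangle\approx\langle v_1,v_3Q_2\rangle\approx\langle v_1Q_2,v_3Q_2\rangle\approx0.
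\]
The pair $v_2,v_3$ is treated in the same way, and the claim follows.

By the claim and Lemma~\ref{average}~(3),
\[
0\leq\|\eta-v_1-v_2-v_3\|^2\approx\|\eta\|^2-\sum_m\|v_m\|^2\approx r_1^2+r_2^2+r_3^2-2\|\eta\|^2.
\]
Together with \eqref{equal}, this gives
\[
2\|\xi_j\|^2\approx2\|\eta\|^2-2r_1^2\lesssim r_2^2+r_3^2-r_1^2\lesssim(r_1+2C\delta_j)^2.
\]
We get \eqref{decay}.
\end{proof}

\section{Proof of main theorem}\label{section_proof}

In this section, we prove Theorem~\ref{gap} and then Theorem~\ref{mainthm}. The letter $C$ denotes constants which do not depend on $g$.

Suppose that Theorem~\ref{gap} fails for infinitely many $g$, and take a non-principal ultrafilter on these $g$. For each of them, replacing the representation by an ultrapower turns a spectral value into an eigenvalue. So we have a vector $x\neq0$ with
\[
\Delta x=\theta x,\qquad0<\theta\leq L^{-2}.
\]
We regard the representation as a real one, denoted by $V$.

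\subsection{Local estimates for an eigenvector}

Put $E_e:=\langle\Delta_ex,x\rangle=\sum_{s\in X_e}\|sx-x\|^2$. We assign each edge to the segment of its lower vertex. Let $\mathcal K$ be the set of edges of a segment for which $\sum_{e\in\mathcal K}E_e$ is largest. Since $\theta>0$, we can rescale $x$ so that this sum is $1$. Then \eqref{bounded} holds.

A path in $\mathcal T$ meets at most $2h$ segments. By Lemma~\ref{local}~(2) and the Cauchy-Schwarz inequality on each segment, we have
\begin{equation}\label{cost}
\|sx-x\|\leq M:=7h\sqrt L\quad\text{for every pair generator }s.
\end{equation}

Put $\beta_e:=\Delta_ex$. Then $\|\beta_e\|^2\leq CE_e$ and $\sum_{e'}\langle\beta_e,\beta_{e'}\rangle=\theta E_e$. If $e$ and $e'$ are disjoint, Lemma~\ref{local}~(1) gives
\begin{equation}\label{positive}
\langle\beta_e,\beta_{e'}\rangle=\sum_{s\in X_e}\sum_{s'\in X_{e'}}\|(s'-1)(sx-x)\|^2\geq0.
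\end{equation}
Each edge meets boundedly many edges. Hence, for every $e$,
\begin{equation}\label{far}
\sum_{e'\cap e=\emptyset}\langle\beta_e,\beta_{e'}\rangle\leq C.
\end{equation}

Define a cutoff function by $\phi_e:=\max\{0,1-{\rm dist}(e,\mathcal K)/L\}$, where adjacent edges are at distance one. The edges with $\phi_e>0$ form a subtree $\mathcal C$. It meets boundedly many segments, so it has $O(L)$ edges. We put
\[
w:=\sum_e\phi_e\beta_e.
\]
Expanding the square, we have
\[
\|w\|^2=\theta\sum_e\phi_e^2E_e-\frac12\sum_{e,e'}(\phi_e-\phi_{e'})^2\langle\beta_e,\beta_{e'}\rangle.
\]
By \eqref{positive}, the disjoint pairs contribute non-positive terms. For adjacent pairs we have $|\phi_e-\phi_{e'}|\leq1/L$, and only boundedly many segments contribute. Therefore
\begin{equation}\label{cutoff}
\|w\|\leq C/L.
\end{equation}

\subsection{A configuration and two reservoirs}

We define a configuration $S$. Its handles are the vertices of $\mathcal C$. Its blocks are the $I_v$ for the low vertices $v\notin\mathcal C$ whose parent lies in $\mathcal C$. There are boundedly many blocks.

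For $e\in\mathcal C$, every element of $X_e$ is a product of moderately many pair generators of $S$. Indeed, for a low vertex $v\in\mathcal C$, the interval $I_v$ is a union of consecutive objects of $S$, and $\partial I_v$ is the band sum of their boundaries. By \eqref{lantern}, $\rho(\partial I_v,\lambda_p)$ is a product of elements $\rho(\partial o,\lambda_p)$, and $t_{\partial I_v}$ is a product of $O(L^2)$ elements $t_{\partial o}$ and $\rho(\partial o,\partial o')$. Each of these has bounded length in the pair generators of $\{o,o',p\}$, where $p$ is the parent of $v$.

By a {\it branch of level $r$} we mean a set $I_v$, where $v$ is the top vertex of a segment of level $r$. For constant $r$, the objects of $S$ meet a number of branches of level $r$ which is bounded independently of $r$. So for a suitable constant $r$, there is a branch of level $r$ which is disjoint from them. Inside it, we take three branches $J_1<J_2<J_3$ of level $r+2$. We add one handle $o_1\in J_3$ to $S$. The cyclic order is now
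\begin{equation}\label{order}
J_1,\quad J_2,\quad o_1,\quad S-\{o_1\}.
\end{equation}

Each of $J_1$ and $J_2$ contains at least $2^{2h/3}/C$ branches $Y$ of level $\lceil2h/3\rceil$. Each such $Y$ has at most $3L\cdot2^{h/3}$ vertices. The branches of level $\lceil5h/6\rceil$ are windows, and each $Y$ contains more than $6|S|$ of them. Let $\Delta_Y$ be the sum of the $\Delta_{e'}$ over the edges with both vertices in $Y$. If $\mathcal E$ is a set of edges which have no vertex in $J_i$, then \eqref{positive}, \eqref{far} and the pigeonhole principle give a branch $Y\subset J_i$ such that
\begin{equation}\label{choice}
\sum_{e\in\mathcal E}\sum_{s\in X_e}\langle\Delta_Y(sx-x),sx-x\rangle\leq C|\mathcal E|\,2^{-2h/3}.
\end{equation}

We first choose $Y\subset J_1$ which satisfies \eqref{choice} for $\mathcal E=\mathcal C$. Let $Z$ be a reservoir of $6|S|$ windows in $Y$, and put $\nu:=\nu(S,Z)$. Let $P$ be the spectral projection of $\Delta_Y$ for the interval $[0,2^{-h/3}]$. It commutes with every mapping class supported outside $\Theta_Y$. We define
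\[
\xi:=P(x-\nu x).
\]
This vector is moderate.

\begin{lem}\label{primitive}
If $s$ is a product of moderately many pair generators of $S$, then $s\xi-\xi\approx P(sx-x)$. If $s\in X_e$ with $e\in\mathcal C$, then $s\xi-\xi\approx sx-x$.
\end{lem}

\begin{proof}
A unit vector $v$ in the range of $P$ is moved by at most $2^{-h/6}$ under $X_{e'}$, for every edge $e'$ in $Y$. By Lemma~\ref{local}~(2), it is clean for $Z$. We apply Proposition~\ref{invariant} to $f=\langle\,\cdot-x,v\rangle$ and evaluate at $x$. This gives $\langle s\nu x-\nu x,v\rangle\approx0$. Since $v$ is arbitrary, $P(s\nu x-\nu x)\approx0$. As $P$ commutes with $s$, we get the first assertion. The second follows from \eqref{choice}, which gives $\|(1-P)(sx-x)\|^2\leq CL\,2^{-h/3}$.
\end{proof}

Next, let $\mathcal E$ be the union of the paths in $\mathcal T$ from the top vertices of the objects of $S$ to the vertices of $Y$. These paths avoid $J_2$, and $|\mathcal E|\,2^{-h/3}$ is moderate. We choose $Y'\subset J_2$ which satisfies \eqref{choice} for this set $\mathcal E$. The right hand side of \eqref{choice} is again negligible. Let $Z'$ be a reservoir of $6|S|$ windows in $Y'$, and put $\nu':=\nu(S,Z')$.

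\begin{lem}\label{near}
The vector $\xi$ is clean for $Z'$, and $\|\xi-\xi\nu'\|\leq CM$.
\end{lem}

\begin{proof}
Let $s'\in X_{e'}$ for an edge $e'$ in $Y'$. By Lemma~\ref{local}, an element $\gamma$ in the support of $\nu$ is a word $s_1\cdots s_m$ of moderate length in the sets $X_e$ with $e\in\mathcal E$, and $s'$ commutes with each letter. Hence
\[
\|(s'-1)(\gamma x-x)\|\leq\sum_{r}\|(s'-1)(s_rx-x)\|\approx0
\]
by the choice of $Y'$. Since $s'$ commutes with $P$, it fixes $\xi$. By Lemma~\ref{local}~(2), $\xi$ is clean for $Z'$.

We check the hypotheses of Proposition~\ref{distance} with $R=CM$. All but boundedly many pairs of consecutive handles of $S$ are edges of $\mathcal C$. So Lemma~\ref{primitive} and \eqref{cost} give
\[
\sum_j\delta_j\lesssim\sum_{e\in\mathcal C}\sqrt{E_e}+CM\leq C\sqrt L+CM.
\]

Let $y$ be a handle of $Z'$ and let $s\in X(o_1,y)$. Write $\nu=\hat\nu\,\nu_{o_1}$, where $\hat\nu$ is the product of the $\nu_o$ for $o\neq o_1$. By \eqref{cost}, $\|\nu x-\hat\nu x\|\leq\|\nu_{o_1}x-x\|\leq CM$. By \eqref{order}, $s$ commutes with $\hat\nu$ and with $P$. Therefore
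\[
\|s\xi-\xi\|\leq\|(1-\hat\nu)(sx-x)\|+2\|\nu x-\hat\nu x\|\leq CM.
\]
For $o\neq o_1$, the set $X(o,y)$ is conjugate to $X(o,o_1)$ by an element of $X(o_1,y)$, by \eqref{switch}. The elements of $X(o,o_1)$ move $\xi$ by at most $CM$, by Lemma~\ref{primitive} and \eqref{cost}. So the same bound, with a larger constant, holds for $X(o,y)$. Now Proposition~\ref{distance} gives the lemma.
\end{proof}

\subsection{The spectral gap}

\begin{proof}[Proof of Theorem~\ref{gap}]
For any vector $\eta$, we have
\[
\langle w,\eta\rangle=\sum_{e\in\mathcal C}\phi_e\sum_{s\in X_e}\langle sx-x,s\eta-\eta\rangle.
\]
By Lemma~\ref{primitive}, $\langle w,\xi\rangle\approx\sum_e\phi_eE_e\geq1$. By Lemma~\ref{near} and Proposition~\ref{invariant}, the vector $\xi\nu'$ is fixed by $X_e$ for all $e\in\mathcal C$, so $\langle w,\xi\nu'\rangle\approx0$. Using \eqref{cutoff} and Lemma~\ref{near}, we obtain
\[
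1\lesssim\langle w,\xi-\xi\nu'\rangle\leq\frac{CM}{L}=\frac{7Ch}{\sqrt L}.
\]
Since $h=O(\log g)$ and $L\geq(\log g)^3$, the right hand side tends to zero. This contradiction proves Theorem~\ref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $X$ be the generating set of Section~\ref{section_tree}. The kernel of $\Delta$ in a unitary representation is the space of invariant vectors. If this space is zero, Theorem~\ref{gap} gives $\langle\Delta v,v\rangle\geq L^{-2}$ for every unit vector $v$. The left hand side is a sum of at most $Cg$ terms $\|sv-v\|^2$ with $s\in X$. This gives the lower bound for $\kappa(\HH_{g,1},X)$. Hence $\HH_{g,1}$ and its quotient $\HH_g$ have property (T).

For the upper bound, consider $\ell^2({\rm H}_1(H_g;\mathbb Z)-\{0\})$, which has no non-zero invariant vector. Each element of $X$ fixes all but at most two of the classes $[b_1],\dots,[b_g]$. So it moves the unit vector $g^{-1/2}\sum_i\delta_{[b_i]}$ by at most $2/\sqrt g$.
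\end{proof}

\section{Proof of Corollaries}\label{section_cor}

\subsection{Proof of Corollary~\ref{cor1}}

A finite index subgroup of $\HH_{g,1}$ or $\HH_g$ has property (T), by Theorem~\ref{mainthm} and \cite[Theorem~1.7.1]{BHV}. A discrete group with property (T) has finite abelianization and has a fixed point on every tree on which it acts~\cite{BHV}. By a theorem of Niblo and Reeves~\cite{NR}, it also has a fixed point on every finite dimensional ${\rm CAT}(0)$ cube complex on which it acts. \qed

\subsection{Proof of Corollary~\ref{cor2}}

Let $\HH_{g,*}$ be the quotient of $\HH_{g,1}$ by the boundary twist. It is an extension of $\HH_g$ by $\pi:=\pi_1(\Sigma_g)$, and it acts on $\pi$ by conjugation. Suppose that $\alpha\in{\rm H}^1(K;\mathbb Q)$ has a finite orbit. Its stabilizer $\Gamma\subset\HH_{g,*}$ has finite index and contains $K$. Put $K':=\Gamma\cap\pi$ and $\bar\Gamma:=\Gamma/K'$. By the transfer, $\alpha$ is the restriction of a unique class $\alpha'\in{\rm H}^1(K';\mathbb Q)$, and $\alpha'$ is $\bar\Gamma$-invariant. We have the exact sequence
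\[
{\rm H}^1(\Gamma;\mathbb Q)\longrightarrow{\rm H}^1(K';\mathbb Q)^{\bar\Gamma}\longrightarrow{\rm H}^2(\bar\Gamma;\mathbb Q)\longrightarrow{\rm H}^2(\Gamma;\mathbb Q).
\]
The Euler class of the central extension $\HH_{g,1}\to\HH_{g,*}$ restricts to a non-zero rational class on the closed surface group $K'$. Multiplication by this class, followed by integration along the fiber, shows that the last map is injective. The first term vanishes by Corollary~\ref{cor1}. Hence $\alpha'=0$, and so $\alpha=0$. \qed

\end{document}
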